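\documentclass{amsart}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\GSet}{\mathbf{GSet}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gpd}{\mathcal{G}}
\newcommand{\two}{\mathbf{2}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\arity}{\mathrm{ar}}
\newcommand{\Tb}{\overline{T}}
\DeclareMathOperator{\cosk}{cosk}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Coherence for weakly invertible cells in a weak $\omega$-category}
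\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Batanin--Leinster weak $\omega$-category changes only up to $\omega$-weak equivalence when one freely adjoins to it an equivalent copy of a cell, or new witnesses for the invertibility of a weakly invertible cell. This strengthens the result of Fujii, Hoshino and Maehara, that pasting preserves weak invertibility, to a coherence theorem in all dimensions. We deduce that weak $\omega$-categories and strict $\omega$-functors carry a folk Quillen model structure, and that every weak $\omega$-groupoid underlies a Grothendieck $\infty$-groupoid.
\end{abstract}

\maketitle

\section{Introduction}
An isomorphism in an ordinary category has exactly one inverse, so one can calculate with isomorphisms without keeping track of any choices. In a weak $\omega$-category the corresponding notion involves infinitely many choices. To exhibit a cell $u\colon x\to y$ as \emph{(weakly) invertible}, one gives cells
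\[
v,w\colon y\to x,\qquad p\colon u\ast v\to\id(x),\qquad q\colon w\ast u\to\id(y),
\]
then does the same for $p$ and $q$, and so on. The totality of these cells is called an \emph{invertibility structure} on $u$.

Fujii, Hoshino and Maehara \cite{FHM1} proved that, in a weak $\omega$-category in the sense of Batanin and Leinster \cite{Batanin,Leinster}, any composite of an $n$-dimensional pasting diagram with invertible $n$-cells is invertible. Thus \emph{some} invertibility structure on the composite can be assembled from those on the factors. Their theorem does not say whether different cells assembled from the same data agree. For example, $p$ and $q$ above yield a cell $v\to w$, and hence two cells $(u\ast v)\ast u\to u$: one cancels the first two factors, and the other the last two. One expects these to be connected by an invertible cell, any two such connecting cells built from the given data to be connected in turn, and so on without end.

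In this paper we prove that all such expectations are correct. Let $X$ be any weak $\omega$-category, and let $X'$ be obtained from $X$ by a possibly transfinite sequence of steps of the following kinds:
\begin{itemize}
\item given a cell $x$, freely adjoin a parallel cell $y$, a cell $u\colon x\to y$, and an invertibility structure on $u$;
\item given an invertible cell, freely adjoin an invertibility structure on it.
\end{itemize}
Our main theorem (Theorem~\ref{thm:main}) says that $X\to X'$ is an \emph{$\omega$-weak equivalence}, that is, essentially surjective in every dimension.

To compare this with \cite{FHM1}, let $\E(B)$ be the weak $\omega$-category freely generated by an $n$-dimensional pasting diagram of shape $B$ with invertibility structures on its $n$-cells. The theorem of \cite{FHM1} amounts to the invertibility of the composites of this universal diagram. We determine $\E(B)$ up to equivalence: it admits a trivial fibration to the free \emph{strict} $\omega$-category on the boundary of $B$ (Corollary~\ref{cor:pasting}). So every cell of $\E(B)$ of dimension $\geq n$ is invertible, and moreover \emph{any two parallel cells of dimension $\geq n$ are connected by an invertible cell}.

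The main theorem is also the missing step in the construction of a homotopy theory of weak $\omega$-categories. We obtain a Quillen model structure on the category of weak $\omega$-categories and strict $\omega$-functors (Corollary~\ref{cor:model}), analogous to the folk model structure of Lafont, M\'etayer and Worytkiewicz \cite{LMW} in the strict case. Finally, we show that the core of a weak $\omega$-category, constructed in \cite{FHM1}, underlies a Grothendieck $\infty$-groupoid, and that weak $\omega$-groupoids and Grothendieck $\infty$-groupoids have the same homotopy category (Theorem~\ref{thm:core}).

\subsection*{Related work}
Benjamin and Markakis \cite{BM} gave an algorithmic form of the theorem of \cite{FHM1}. With a view to a (semi-)model structure, Fujii, Hoshino and Maehara proved the 2-out-of-3 property of $\omega$-weak equivalences \cite{FHM2} and characterised the intended fibrations by a lifting property \cite{FHM3}. We use results of all three of their papers, including the theorem that we strengthen. Benjamin, Champin and Markakis \cite{BCM} record the existence of the model structure as an open problem, and state the expectation that invertibility structures are unique, which we confirm in Corollary~\ref{cor:unique}. The contractibility of the \emph{strict} walking equivalence is due to Hadzihasanovic, Loubaton, Ozornova and Rovelli \cite{HLOR}.

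The closest work is OpenAI's proof \cite{OpenAI} of Henry's pushout conjecture \cite{Henry}, which gives a left semi-model structure on Grothendieck $\infty$-groupoids. The overall plan of our induction appears there: pass to coskeletal objects (as studied in \cite{HL}), descend on the dimension of the duplicated cell, and at each step use a partial path object and a retract argument. That proof concerns groupoids, for which the contractibility of the free object on an arrow is built into the definition. Here the contractibility of the walking equivalence is part of what has to be proved, and the surrounding cells need not be invertible. We deal with this by first constructing objects of \emph{arbitrary} arrows, by means of a descent lemma (Subsections~\ref{subsec:descent} and~\ref{subsec:arrow}). A second new ingredient, the marking of degenerate paths in Subsection~\ref{subsec:main}, removes the cofibrancy hypothesis present in \cite{OpenAI}, and this is why we obtain a full model structure.

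\subsection*{Outline of the paper}
Section~\ref{sec:prelim} fixes notation, explains how to put weak $\omega$-category structures on globular sets, and lists the known facts about invertible cells that we need. Section~\ref{sec:main} contains the proof of the main theorem, followed by its applications.

\section{Weak \texorpdfstring{$\omega$}{omega}-categories and their invertible cells}
\label{sec:prelim}
In this section we gather background material. A full account of the definition of weak $\omega$-category can be found in \cite[Section~2]{FHM1}.

\subsection{Notation}
We write $G^n$ for the representable globular set of dimension $n$, and $\iota_n\colon\partial G^n\to G^n$ for its boundary inclusion. A globular map is a \emph{trivial fibration} if it has the right lifting property with respect to $\iota_n$ for all $n\geq 0$.

Let $T$ be the monad on $\GSet$ for strict $\omega$-categories, and $(L,\arity,\kappa)$ the initial globular operad (that is, cartesian monad over $T$) with contraction. We write $\W$ for the category of $L$-algebras, and $F\colon\GSet\to\W$ for the free functor. The objects of $\W$ are the \emph{weak $\omega$-categories}. Its morphisms are the strict $\omega$-functors, which we simply call \emph{maps}. Strict $\omega$-categories are regarded as objects of $\W$ via $\arity\colon L\to T$, and each component $FB\to TB$ of $\arity$ is a trivial fibration.

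We identify a pasting scheme with its realisation $B\in\GSet$; it is \emph{of dimension $n$} if it has no cells above dimension $n$. A \emph{pasting diagram} of shape $B$ in $X$ is a globular map $d\colon B\to X$. We call $\phi\in(L1)_n$ an \emph{operation}, and when its arity is $B$ and $X\in\W$, we write $\phi(d)\in X_n$ for its value at $d$. If $n\geq1$, the $(n-1)$-dimensional boundary $\partial B$ embeds in $B$ as its source and as its target. We write $sd$ and $td$ for the two restrictions of $d$, so that $\phi(d)\colon(s\phi)(sd)\to(t\phi)(td)$.

The standard pasting instructions give identities $\id(x)$ and binary composites, which are written in diagrammatic order. In particular, for a $(k+1)$-cell $u$ and a $j$-cell $f\colon a\to b$ with $j>k$ and $t_ku=s_kf$, there is a $j$-cell $u\ast_kf$. When $j>k+1$, its type is $u\ast_ka\to u\ast_kb$. The same applies to $f\ast_ku$; see \cite[Section~2.3]{FHM2}.

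\subsection{Constructing weak \texorpdfstring{$\omega$}{omega}-categories dimension by dimension}
A globular set is \emph{$N$-coskeletal} if, for every $j>N$, each parallel pair of $(j-1)$-cells bounds exactly one $j$-cell. The reflection $\cosk_NZ$ of a globular set $Z$ into the $N$-coskeletal ones agrees with $Z$ in dimensions $\leq N$. Let $\W_N\subseteq\W$ be the full subcategory of $N$-coskeletal weak $\omega$-categories, and put $\W_\omega=\W$.

Since $(LZ)_j$ depends only on the cells of $Z$ of dimension $\leq j$, the functor $\cosk_N$ lifts to a reflection $\W\to\W_N$. The category $\W_N$ is a small orthogonality class in the locally presentable category $\W$, so it is locally presentable.

An \emph{$n$-structure} on a globular set $Z$ is a weak $\omega$-category structure on $\cosk_nZ$. Equivalently, it is an action on $Z$ of the operations of dimension $\leq n$ which satisfies the algebra axioms in those dimensions. A weak $\omega$-category structure is thus a compatible sequence of $n$-structures. By a \emph{generator} we mean an operation $\psi=\kappa(\langle\phi,\phi'\rangle,B)\colon\phi\to\phi'$ supplied by the contraction. The following is a form of the known freeness of $L$ \cite{Cheng,Bourke}.

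\begin{lemma}\label{lem:free}
Every globular set $Z$ has a unique $0$-structure. For $n\geq1$, the following hold.
\begin{enumerate}
\item Let an $(n-1)$-structure on $Z$ be given. For each $n$-dimensional generator $\psi\colon\phi\to\phi'$ and each pasting diagram $d$ of shape $\arity(\psi)$ in $Z$, choose an $n$-cell $\phi(sd)\to\phi'(td)$. Then the given structure extends to an $n$-structure in which $\psi(d)$ is the chosen cell.
\item A globular map $f$ between globular sets with $n$-structures preserves these structures as soon as it preserves the generators of dimension $\leq n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By initiality, $L$ has no proper suboperad closed under $\kappa$. The operations whose $0$-dimensional source and target are the unit form a suboperad closed under $\kappa$, so $(L1)_0$ is a singleton. This gives the first claim. For (2), apply the same reasoning to the operations which, together with all their iterated sources and targets, are preserved by $\cosk_nf$.

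For (1), recall that algebra structures on $Z$ correspond to operad morphisms into the endomorphism operad $\End(Z)$ \cite[Section~6.4]{Leinster}. A positive-dimensional operation of $\End(Z)$ of arity $B$, with source $\theta$ and target $\theta'$, assigns a cell $\theta(sd)\to\theta'(td)$ to each $d\colon B\to Z$. Form the pullback of operads
\[
O=L\times_{\End(\cosk_{n-1}Z)}\End(\cosk_nZ).
\]
The projection $O1\to L1$ has unique lifts against $\iota_j$ for $j\neq n$, and our choices specify a lift of each $n$-dimensional generator. Hence $O$ acquires a contraction preserved by $O\to L$. Initiality provides a contraction-preserving section $L\to O$, which is the required $n$-structure.
\end{proof}

\begin{lemma}\label{lem:extension}
Let $Y_0\subseteq Y$ be a subobject and $p\colon X_0\to Y_0$ a trivial fibration in $\W_N$. Then there is a trivial fibration $X\to Y$ in $\W_N$ whose pullback to $Y_0$ is $p$.
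\end{lemma}
\begin{proof}
Define a globular set $X$ over $Y$ by induction on dimension. Its $j$-cells are those of $X_0$, together with one cell $a\to b$ over $y$ for each $j$-cell $y$ of $Y$ outside $Y_0$ and each parallel pair $(a,b)$ in $X$ over the boundary of $y$. (For $j=0$ we add one cell for each such $y$.) The preimage of $Y_0$ is $X_0$. By treating the cases $y\in Y_0$ and $y\notin Y_0$ separately, we see that $X\to Y$ is a trivial fibration and that $X$ is $N$-coskeletal.

Now apply Lemma~\ref{lem:free} inductively, keeping $X_0\to X$ and $X\to Y$ structure-preserving. If $d$ lies in $X_0$, let $\psi(d)$ be its value in $X_0$. Otherwise let $\psi(d)$ be any cell with the required boundary lying over the corresponding value in $Y$.
\end{proof}

\subsection{Invertible cells}
The \emph{invertible} cells of $X\in\W$ form the largest set of positive-dimensional cells with the following property: for each $n$-cell $u\colon x\to y$ in the set, there are $v\colon y\to x$ and cells $u\ast_{n-1}v\to\id(x)$ and $v\ast_{n-1}u\to\id(y)$ in the set. We write $x\sim y$ if there is an invertible cell $x\to y$.

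An \emph{invertibility structure} on an $n$-cell $u\colon x\to y$ consists, coinductively, of $n$-cells $v,w\colon y\to x$, cells $p\colon u\ast_{n-1}v\to\id(x)$ and $q\colon w\ast_{n-1}u\to\id(y)$, and invertibility structures on $p$ and $q$.

A map $f\colon X\to Y$ is an \emph{$\omega$-weak equivalence}, or a \emph{weak equivalence} for short, if the following conditions hold. For each $0$-cell $y$ of $Y$ there is $x$ with $fx\sim y$. For each parallel pair $(a,b)$ in $X$ and each $y\colon fa\to fb$, there is $x\colon a\to b$ with $fx\sim y$.

\begin{theorem}[Fujii--Hoshino--Maehara]\label{thm:known}
Let $X$ be a weak $\omega$-category and $n\geq1$.
\begin{enumerate}
\item If $\phi\in(L1)_n$ has arity $B$, and $d\colon B\to X$ sends all $n$-cells to invertible cells, then $\phi(d)$ is invertible \cite[Theorem~3.3.7]{FHM1}.
\item The relation $\sim$ is an equivalence relation. The $(n-1)$-cells of $X$ and the $\sim$-classes $[u]$ of $n$-cells form a category $h_nX$ under $\ast_{n-1}$, and $[u]$ is an isomorphism if and only if $u$ is invertible. Maps preserve invertible cells, and trivial fibrations in $\W$ reflect them \cite[Sections~3.2 and~3.3]{FHM1}.
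\item Let $u\colon x\to y$ be an invertible $n$-cell. For each $n$-cell $w\colon x\to z$ there is $v\colon y\to z$ with $w\sim u\ast_{n-1}v$. For each parallel pair $(a,b)$ of cells of dimension $\geq n$ with $(n-1)$-source $y$, and each $w\colon u\ast_{n-1}a\to u\ast_{n-1}b$, there is $v\colon a\to b$ with $w\sim u\ast_{n-1}v$. In both cases $v$ is invertible if $w$ is. The same holds for composition with $u$ on the other side \textup{(\cite[Theorem~3.2.14]{FHM2}, as stated in \cite[Section~2.3]{FHM3})}.
\item Weak equivalences have the 2-out-of-3 property \cite[Section~3]{FHM2}.
\item A cell is invertible if and only if it admits an invertibility structure \textup{(\cite[Section~3]{FHM3}, following \cite{Rice})}.
\end{enumerate}
\end{theorem}

We use (2), (4) and (5) without further mention, and refer to (3) as \emph{division}. It is immediate that trivial fibrations in $\W$ are weak equivalences, and that weak equivalences are closed under retracts.

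\subsection{Loop-free strict \texorpdfstring{$\omega$}{omega}-categories}
\label{subsec:loopfree}
Call a strict $\omega$-category \emph{loop-free} if, whenever it has cells $u\colon x\to y$ and $v\colon y\to x$, the cell $u$ is an identity. Its invertible cells are then precisely the identities.

For globular sets $B_1,\dots,B_l$ with $l\geq0$, let $[B_1,\dots,B_l]$ be the globular set with $0$-cells $0,\dots,l$ whose hom from $i-1$ to $i$ is $B_i$ and whose other homs are empty. For strict $\omega$-categories $Z_1,\dots,Z_l$, let $[Z_1,\dots,Z_l]$ be the strict $\omega$-category with the same $0$-cells whose hom from $i$ to $i'$ is $Z_{i+1}\times\dots\times Z_{i'}$ if $i\leq i'$, and empty otherwise. The pasting schemes are exactly the globular sets generated by the bracket operation, and
\[
T[B_1,\dots,B_l]=[TB_1,\dots,TB_l];
\]
see \cite[Section~8.1 and Appendix~F]{Leinster}. Products, subobjects and brackets preserve loop-freeness. In particular, $TB$ is loop-free for each pasting scheme $B$.

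A \emph{bracket expression of depth $0$} is a variable. One \emph{of depth $k+1$} is a list $[C_1,\dots,C_l]$ of expressions of depth $k$ with disjoint sets of variables. For each $k$, a pasting scheme can be written as $C(B^1,\dots,B^r)$, where $C$ has depth $k$, $r\geq0$, and the $B^c$ are pasting schemes. Its $k$-cells are then the $0$-cells of the $B^c$.

For strict $\omega$-categories $Z^c$, the cells of $C(Z^1,\dots,Z^r)$ of dimension $<k$ do not depend on the $Z^c$. A cell of dimension $j\geq k$ is given by its boundary in dimensions $<k$, together with a $(j-k)$-cell of $Z^c$, its \emph{$c$-th component}, for each $c$ in a set determined by that boundary.

\begin{lemma}\label{lem:chain}
Let $C$ have depth $k$, let $d$ be a pasting diagram in $C(Z^1,\dots,Z^r)$, and let $1\leq c\leq r$. Any two objects of $Z^c$ that occur as $c$-th components of $k$-cells of $d$ are joined by a $1$-cell in at least one direction.
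\end{lemma}
\begin{proof}
Let $[D_1,\dots,D_e]$ be the shape of $d$. If $k=0$, the claim holds because consecutive $0$-cells of this shape are joined by a $1$-cell. Otherwise let $C=[C_1,\dots,C_l]$, with the $c$-th variable occurring in $C_a$. As $d$ is monotone on $0$-cells, there is at most one $i$ with $d(i-1)<a\leq d(i)$. Only the cells of this $D_i$ have a coordinate in the factor given by $C_a$, and these coordinates form a pasting diagram of shape $D_i$. The claim follows by induction on $k$.
\end{proof}

For a strict $\omega$-category $Z$ and $1\leq N<\omega$, let $\tau_NZ$ be obtained by discarding the cells above dimension $N$, identifying parallel $N$-cells, and taking the $N$-coskeleton. Put $\tau_\omega Z=Z$. Then $\tau_NZ$ is a strict $\omega$-category in $\W_N$. It is loop-free if $Z$ is, since all its cells above dimension $N$ are identities. The functor $\tau_N$ preserves finite products and, for $N\geq2$, acts on homs as $\tau_{N-1}$. Hence, for $C$ of depth $k<N<\omega$,
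\begin{equation}\label{eqn:tau}
\tau_NC(Z^1,\dots,Z^r)=C(\tau_{N-k}Z^1,\dots,\tau_{N-k}Z^r).
\end{equation}
Finally, the map $\cosk_NFB\to\tau_NTB$ induced by $\arity$ is a trivial fibration. Lifts in dimensions $\leq N$ come from $FB\to TB$, and the higher ones from coskeletality.

\section{The main theorem}
\label{sec:main}
In this section we define anodyne maps, which include the free extensions described in the introduction, and prove that they are weak equivalences. We do this first in $\W_N$ for finite $N$ and cofibrant domains, and then in general.

\subsection{The definition of anodyne maps}
For $n\geq1$, let $\E^n\in\W$ represent $n$-cells equipped with an invertibility structure. It is obtained from $FG^n$ by attaching the cells of such a structure one after another. Let $\gamma_n\colon FG^{n-1}\to\E^n$ pick out the source of the universal $n$-cell.

\begin{definition}
Let $m\geq0$. A map $f\colon X\to Y$ is an \emph{$m$-fibration} if, for each cell $x$ of $X$ of dimension $\geq m$, each invertible cell $fx\to y$ is the image of an invertible cell with source $x$. A \emph{fibration} is a $0$-fibration.
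\end{definition}

The fibrations are the \emph{$\omega$-equifibrations} of \cite{FHM3}. They include the trivial fibrations, and all maps into a loop-free strict $\omega$-category, such as the terminal one. The next lemma refines the characterisation in \cite[Section~4]{FHM3} by keeping track of dimensions.

\begin{lemma}\label{lem:lift-structure}
Let $f\colon X\to Y$ be an $m$-fibration and $u\colon x\to y$ an invertible $n$-cell of $X$ with $n>m$. Then every invertibility structure on $fu$ is the image of one on $u$. Consequently, a map is an $m$-fibration if and only if it has the right lifting property with respect to $\gamma_n$ for all $n>m$.
\end{lemma}
\begin{proof}
Write $\ast$ for $\ast_{n-1}$. Suppose we are given $v\colon fy\to fx$ and an invertible $p\colon fu\ast v\to\id(fx)$. Choose $v_0\colon y\to x$ and an invertible $p_0\colon u\ast v_0\to\id(x)$. By division, there is an invertible $\theta\colon fv_0\to v$ with $[fu\ast\theta][p]=[fp_0]$ in $h_{n+1}Y$. Lift it to an invertible $\theta'\colon v_0\to v'$, and let $p_1$ represent $[u\ast\theta']^{-1}[p_0]$. Then $fp_1\sim p$. Lifting a witness of this relation gives an invertible $p'\colon u\ast v'\to\id(x)$ with $fp'=p$.

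The pair $(w,q)$ is lifted symmetrically. As the lifts of $p$ and $q$ are invertible, we may repeat the argument with them, and so lift the whole structure. The last assertion follows.
\end{proof}

From now on we work in $\W_N$ for some $1\leq N\leq\omega$. Colimits are taken in $\W_N$, the symbols $F$, $\E^n$ and $\gamma_n$ denote the reflections into $\W_N$, and $\Tb=\tau_NT$. The letter $m$ denotes a natural number with $m\leq N$.

\begin{definition}
A map in $\W_N$ is a \emph{cofibration} (resp.\ is \emph{$m$-anodyne}) if it has the left lifting property with respect to all trivial fibrations (resp.\ all $m$-fibrations) in $\W_N$. \emph{Anodyne} means $0$-anodyne.
\end{definition}

By the small object argument, these are the left classes of the weak factorisation systems generated by $\{F\iota_n\}_{n\geq0}$ and $\{\gamma_n\}_{n>m}$ respectively. Note that \emph{attaching cells of dimension $\geq j$ does not change the cells of dimension $<j$}. Indeed, for $1\leq j\leq N$ the left adjoint $\cosk_{j-1}$ inverts such attachments, and for $j>N$ they are isomorphisms.

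\begin{lemma}\label{lem:basic}
The following hold in $\W_N$.
\begin{enumerate}
\item An $m$-anodyne map is a cofibration, has a retraction, and is bijective in dimensions $<m$.
\item A weak equivalence which is an $m$-fibration and is bijective in dimensions $<m$ is a trivial fibration.
\item Let $S$ be loop-free. Then maps into $S$ extend uniquely along anodyne maps, and weak equivalences into $S$ are trivial fibrations.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), trivial fibrations and maps to the terminal object are $m$-fibrations, and for $n>m$ the map $\gamma_n$ attaches only cells of dimension $\geq m$. For (2), a lifting problem against $\iota_j$ with $j\geq m$ can be solved up to an invertible cell, and the target of a lift of that cell is an exact solution. For (3), every cell of an invertibility structure in $S$ is an identity, so maps into $S$ extend uniquely along each $\gamma_n$. The second claim is (2) with $m=0$.
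\end{proof}

We shall consider the following statements about $\W_N$.
\begin{itemize}
\item[$(H_m)$] Every $m$-anodyne map with cofibrant domain is a weak equivalence.
\item[$(H'_m)$] For every pasting scheme $B$ and every $m$-anodyne map $FB\to Z$, the unique extension $Z\to\Tb B$ of $FB\to\Tb B$ is a trivial fibration.
\end{itemize}
By Lemma~\ref{lem:basic}(3), $(H_m)$ implies $(H'_m)$. Our way of proving $(H_m)$ is the following variant of Quillen's path object argument (cf.\ \cite{OpenAI}).

\begin{lemma}\label{lem:path-argument}
Let $P$ be an endofunctor of $\W_N$, with natural trivial fibrations $p_0,p_1\colon PY\to Y$ such that $(p_0,p_1)\colon PY\to Y\times Y$ is an $m$-fibration for every $Y$. If $p_0\colon PX\to X$ has a section $e$ in $\W_N$, then every $m$-anodyne map $i\colon X\to Y$ is a weak equivalence.
\end{lemma}
\begin{proof}
Let $Q$ be the pullback of $p_1\colon PY\to Y$ along $i$, and let $g=(Pi\circ e,\,p_1e)\colon X\to Q$. The composite of $g$ with the trivial fibration $Q\to X$ is the weak equivalence $p_1e$, so $g$ is a weak equivalence. The map $Q\to Y$ induced by $p_0$ is a composite $Q\to Y\times X\to Y$ of $m$-fibrations, and its composite with $g$ is $i$. Lifting $i$ against it exhibits $i$ as a retract of $g$.
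\end{proof}

\subsection{Paths}
Under the hypothesis $(H'_m)$, we construct a globular set of paths which are stationary below dimension $m$. At this point we put no operations on it.

Suppose we have a cocontinuous functor $I\colon\GSet\to\W_N$ and natural transformations $i_0,i_1\colon F\to I$ and $\rho\colon I\to F$ with $\rho i_0=\rho i_1=1$. The right adjoint $\Pi$ of $I$ is given by $(\Pi Y)_j=\W_N(IG^j,Y)$. It comes with natural globular maps $\pi_0,\pi_1\colon\Pi Y\to Y$ and $\delta\colon Y\to\Pi Y$ satisfying $\pi_0\delta=\pi_1\delta=1$. We call $\pi_0U$ and $\pi_1U$ the \emph{ends} of a cell $U$ of $\Pi Y$. For $\epsilon\in\{0,1\}$, put
\[
M^j_\epsilon=I\partial G^j\amalg_{F\partial G^j}FG^j,\qquad
M^j=I\partial G^j\amalg_{F\partial G^j\amalg F\partial G^j}(FG^j\amalg FG^j),
\]
where the first pushout uses $i_\epsilon$. These objects represent the boundary of a $j$-cell of $\Pi Y$ together with one end and with both ends, respectively.

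\begin{proposition}\label{prop:paths}
Assume $(H'_m)$. Then there is $(I,i_0,i_1,\rho)$ as above with the following properties.
\begin{enumerate}
\item For $j<m$, we have $IG^j=FG^j$, and $i_0,i_1,\rho$ are identities there. For $j\geq m$, the map $M^j\to IG^j$ is obtained by attaching cells of dimension $\geq j$.
\item For each inclusion $D\subseteq B$ of globular sets and each $\epsilon$, the map $ID\amalg_{FD}FB\to IB$ induced by $i_\epsilon$ is $m$-anodyne.
\item The globular set $\Pi Y$ is $N$-coskeletal, and $\pi_0,\pi_1$ are trivial fibrations. If $Y$ is loop-free, both are inverse to $\delta$.
\item If $Z\to S$ is a trivial fibration, then $\Pi Z\to\Pi S\times_{S\times S}(Z\times Z)$ has the right lifting property with respect to $\iota_j$ for all $j\geq m$.
\item Let $j\geq m$ and $U\in(\Pi Y)_j$. For $\epsilon=0,1$, let $\alpha_\epsilon$ be an invertible $(j+1)$-cell of $Y$ with source $\pi_\epsilon U$. Then $\Pi Y$ has a $(j+1)$-cell with source $U$ and ends $\alpha_0,\alpha_1$.
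\end{enumerate}
\end{proposition}
\begin{proof}
We define $IG^j$ by induction on $j$, so that (1) holds and each $M^j_\epsilon\to IG^j$ is $m$-anodyne. This gives (2), since inclusions of globular sets are built by attaching cells.

Let $j\geq m$. By induction, $i_\epsilon\colon F\partial G^j\to I\partial G^j$ is $m$-anodyne, and hence so is $FG^j\to M^j_\epsilon$. Consider the map $M^j\to FG^j\to\Tb G^j$ induced by $\rho$. Its restriction to $M^j_\epsilon$ is a trivial fibration by $(H'_m)$. Since $M^j$ is obtained from $M^j_\epsilon$ by attaching a $j$-cell, the map $M^j\to\Tb G^j$ has lifts against $\iota_l$ for $l<j$. The small object argument for $\{F\iota_l\}_{l\geq j}$ therefore gives a factorisation
\[
M^j\to IG^j\to\Tb G^j
\]
whose second map is a trivial fibration. We extend $\rho$ to $IG^j$ by lifting $M^j\to IG^j$ against $FG^j\to\Tb G^j$.

Factor the cofibration $M^j_\epsilon\to IG^j$ as an $m$-anodyne map followed by an $m$-fibration $Z\to IG^j$. The latter is bijective in dimensions $<m$, and it is a weak equivalence because $Z\to\Tb G^j$ is one by $(H'_m)$. So it is a trivial fibration. Hence $M^j_\epsilon\to IG^j$ is a retract of $M^j_\epsilon\to Z$, and is $m$-anodyne. This completes the construction.

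For (3), the maps $I\partial G^j\to M^j\to IG^j$ are isomorphisms when $j>N$, so $\Pi Y$ is $N$-coskeletal. The other claims follow from (2) and Lemma~\ref{lem:basic}(1) and~(3). Property (4) holds because $M^j\to IG^j$ is a cofibration for $j\geq m$.

For (5), let $Z$ be obtained from $IG^j$ by attaching a copy of $\E^{j+1}$ along $\gamma_{j+1}$ at each end. After a choice of invertibility structures, the given data define a map $Z\to Y$, so it is enough to solve the problem in $Z$. By $(H'_m)$, we have a trivial fibration $Z\to\Tb G^j$. It sends both $\alpha_\epsilon$ to the identity on the generating $j$-cell $c$, so $\delta(\id(c))$ solves the problem in $\Tb G^j$. By (4) we can lift first the target of this solution, and then the solution itself.
\end{proof}

\subsection{Descent}
\label{subsec:descent}
The next lemma recognises certain pushouts without any analysis of their cells. Instead, we exhibit the pushout as a retract of a weak $\omega$-category which is a plain union of two pieces.

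\begin{lemma}[Descent]\label{lem:descent}
Assume $(H_m)$. Let $S\in\W_N$ be loop-free, with subobjects $S_1,S_2$ in $\W_N$ such that every pasting diagram in $S$ lies in $S_1$ or in $S_2$. Put $S_0=S_1\cap S_2$, and write $Z|_i=Z\times_SS_i$ for any $Z$ over $S$.

Let $K$ be the pushout of cofibrations $K_1\leftarrow K_0\to K_2$ with $K_0$ cofibrant, and let $q\colon K\to S$ be a map. Suppose that
\begin{itemize}
\item $q$ restricts to a trivial fibration $K_i\to S_i$ for $i=0,1,2$, and
\item $K_0\to K_i|_0$ is bijective in dimensions $<m$ for $i=1,2$.
\end{itemize}
Then $q$ is a trivial fibration.
\end{lemma}
\begin{proof}
Choose factorisations
\[
K_i\to R_i\to K|_i\quad(i=1,2),\qquad\text{and then}\qquad K_0\to R_0\to R_1|_0\times_{K|_0}R_2|_0,
\]
each consisting of an $m$-anodyne map followed by an $m$-fibration. By $(H_m)$ and Lemma~\ref{lem:basic}(3), $R_i\to S_i$ is a trivial fibration for $i=0,1,2$.

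Let $i\in\{1,2\}$. The map $R_0\to R_i|_0$ is a composite of two $m$-fibrations. It is a weak equivalence, because its domain and codomain map compatibly to $S_0$ by trivial fibrations. It is bijective in dimensions $<m$, where it agrees with $K_0\to K_i|_0$. So it is a trivial fibration. By Lemma~\ref{lem:extension}, it extends to a trivial fibration $R'_i\to R_i$ with $R'_i|_0=R_0$.

Let $R$ be the pushout of $R'_1\supseteq R_0\subseteq R'_2$ \emph{in globular sets}. It has a globular map to $K$, and $R|_i=R'_i$. Thus every pasting diagram in $R$ lies in $R'_1$ or $R'_2$; that is, $LR$ is the union of $LR'_1$ and $LR'_2$. Their intersection is $LR_0$, so the two structure maps glue to a globular map $LR\to R$. Since the multiplication of $L$ is cartesian, $L^2R$ is likewise the union of $L^2R'_1$ and $L^2R'_2$, and so the algebra axioms hold. Hence $R$ is a weak $\omega$-category, and $R\to K$ is a map in $\W$.

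Consider a lifting problem for $R\to S$ against $\iota_j$. The given cell of $S$ lies in some $S_i$, so the given boundary and any solution lie in $R'_i$. It follows that $R\to S$ is a trivial fibration, with unique lifts for $j>N$. In particular $R\in\W_N$.

Finally, for $i=1,2$, choose a diagonal in the square
\[
\begin{tikzcd}
K_0\arrow[r]\arrow[d]&R'_i\arrow[d]\\
K_i\arrow[r]\arrow[ur,dashed]&R_i,
\end{tikzcd}
\]
whose top map is $K_0\to R_0\subseteq R'_i$. The two diagonals induce a section $K\to R$ of $R\to K$. So $q$ is a retract of the trivial fibration $R\to S$.
\end{proof}

\subsection{Arrow objects}
\label{subsec:arrow}
Throughout this subsection we fix $0\leq k<N<\omega$ and assume $(H_{k+1})$; the aim is to prove $(H_k)$. Let $\Pi$ be given by Proposition~\ref{prop:paths} with $m=k+1$, and write $\ast$ for $\ast_k$. The following definition is modelled on the recursive description of cylinders in \cite{LMW}.

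\begin{definition}
For $Y\in\W_N$, we define a globular set $AY$ and globular maps $p_0,p_1\colon AY\to Y$ as follows.
\begin{itemize}
\item In dimensions $<k$, the globular set $AY$ agrees with $Y$, and $p_0,p_1$ are identities.
\item A $k$-cell is a $(k+1)$-cell $u$ of $Y$. Its source and target, if $k\geq1$, are $s_{k-1}u$ and $t_{k-1}u$. We put $p_0u=s_ku$ and $p_1u=t_ku$.
\item For $j>k$, a $j$-cell with $k$-source $u\colon a\to b$ and $k$-target $u'\colon a'\to b'$ is a tuple $(f,g,h,U,V)$. Here $f,g,h$ are $j$-cells of $Y$ whose $k$-dimensional boundaries are $(a,a')$, $(b,b')$ and $(a,b')$ respectively, and $U,V$ are $j$-cells of $\Pi Y$ with
\[
\pi_0U=f\ast u',\qquad \pi_0V=u\ast g,\qquad \pi_1U=h=\pi_1V.
\]
For $j>k+1$, sources and targets are taken componentwise. The maps $p_0$ and $p_1$ send this cell to $f$ and $g$ respectively.
\end{itemize}
\end{definition}

This construction is functorial in $Y$, and $AY$ is $N$-coskeletal because $Y$ and $\Pi Y$ are.

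If $Y$ is loop-free, then $\Pi Y\cong Y$, so a cell above dimension $k$ is just a tuple $(u,u',f,g)$ with $f\ast u'=u\ast g$. In this case $AY$ is a strict $\omega$-category, and $p_0,p_1$ are strict $\omega$-functors. Composition along a dimension $<k$ is performed on all components, including $u$ and $u'$. Composition along a dimension $\geq k$ is performed on $f$ and $g$. Identities are formed in the same way, and the defining equation is preserved by the associativity, unit and interchange laws of $Y$. We call this the \emph{strict structure} on $AY$.

To define operations on $AY$ in general, we study the universal pasting diagram. Fix a pasting scheme $B$. The functor $Y\mapsto\GSet(B,AY)$ is represented by the object $K\in\W_N$ freely generated by the following data:
\begin{itemize}
\item the cells of $B$ of dimension $<k$;
\item for each $k$-cell $x$ of $B$, two $k$-cells $(x,0),(x,1)$ with the boundary of $x$, and a cell $u_x\colon(x,0)\to(x,1)$;
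\item for each higher cell $z$ of $B$, cells $f_z,g_z,h_z$ of $K$ and cells $U_z,V_z$ of $\Pi K$, with the boundaries and ends prescribed by the definition of $A$.
\end{itemize}
Here adjoining $U_z$ or $V_z$ means taking a pushout of $M^j\to IG^j$, where $j$ is the dimension of $z$.

Write $B=C(B^1,\dots,B^r)$ with $C$ of depth $k$, let $\two$ be the category $0\to1$, and put
\[
S=\tau_NC(TB^1\times\two,\dots,TB^r\times\two).
\]
This is loop-free. There is a pasting diagram $B\to AS$ in which $u_x$ is the arrow $(x,0)\to(x,1)$ of the relevant $TB^c\times\two$, and $f_z,g_z$ are the copies of $z$ over $0$ and $1$. Let $q\colon K\to S$ be the map classifying it.

\begin{example}
For $k=0$ and $B=G^1$, the object $K$ is generated by
\[
\begin{tikzcd}[sep=large]
(x,0)\arrow[r,"f"]\arrow[d,"u_x"']\arrow[dr,"h" description]&(y,0)\arrow[d,"u_y"]\\
(x,1)\arrow[r,"g"']&(y,1)
\end{tikzcd}
\]
with the two triangles filled by $U$ and $V$, and $S$ is the commutative square. No side is invertible, so we cannot solve for one side in terms of the others. However, each triangle on its own is a $1$-anodyne extension of the free object on a pasting scheme, and every pasting diagram in $S$ stays within one triangle. This is the situation of Lemma~\ref{lem:descent}.
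\end{example}

\begin{proposition}\label{prop:prism}
The map $q\colon K\to S$ is a trivial fibration.
\end{proposition}
\begin{proof}
We assign a \emph{support} to each generating datum above dimension $k$. That of $u_x$ is $\{(x,0),(x,1)\}$. If $z$ has $k$-source $x$ and $k$-target $y$, the supports are
\begin{gather*}
f_z:\{(x,0),(y,0)\},\qquad g_z:\{(x,1),(y,1)\},\qquad h_z:\{(x,0),(y,1)\},\\
U_z:\{(x,0),(y,0),(y,1)\},\qquad V_z:\{(x,0),(x,1),(y,1)\}.
\end{gather*}
For $O\subseteq B_k\times\{0,1\}$, let $G_O$ be the globular set consisting of the cells of $B$ of dimension $<k$ and the $k$-cells in $O$. Let $K_O$ be obtained from $FG_O$ by adjoining the data whose support is contained in $O$. The boundary and ends of each datum involve only data supported in its own support, so $K_O$ is well defined. It is cofibrant, and inclusions $O\subseteq O'$ induce cofibrations.

By \eqref{eqn:tau}, $S=C(Z^1,\dots,Z^r)$ with $Z^c=\tau_{N-k}(TB^c\times\two)$. Let $S_O\subseteq S$ be obtained by replacing each $Z^c$ with its full subcategory on the objects in $O$. Then $q$ restricts to $q_O\colon K_O\to S_O$. In dimensions $\leq k$, this map is $\arity\colon LG_O\to TG_O$.

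For each $c$, write $B^c=[B^c_1,\dots,B^c_{l_c}]$, with $0$-cells $x^c_0,\dots,x^c_{l_c}$. Call $O$ \emph{admissible} if
\[
O=\bigcup_c\ \{(x^c_i,0)\mid i\leq b_c\}\cup\{(x^c_i,1)\mid i\geq a_c\}
\]
for some integers $0\leq a_c,b_c\leq l_c$ with $a_c\leq b_c+1$. We show by induction on the size of $O$ that $q_O$ is a trivial fibration whenever $O$ is admissible. The proposition is the case where $(a_c,b_c)=(0,l_c)$ for all $c$.

Suppose first that $a_c\geq b_c$ for all $c$. For each $c$, writing $a=a_c$, we list the data of $K_O$ above dimension $k$ that come from $B^c$.
\begin{itemize}
\item If $a=b_c+1$, they are $f_z$ for $z\in B^c_i$ with $i<a$, then $h_z$ for $z\in B^c_a$, and $g_z$ for $z\in B^c_i$ with $i>a$. These form a copy $\widetilde B^c$ of $B^c$.
\item If $a=b_c$, there are $f_z$ for $z\in B^c_i$ with $i\leq a$, the cell $u_{x^c_a}$, and $g_z$ for $z\in B^c_i$ with $i>a$. These form the pasting scheme $\widetilde B^c=[B^c_1,\dots,B^c_a,G^0,B^c_{a+1},\dots,B^c_{l_c}]$. The remaining data are the pairs $(h_z,U_z)$ for $z\in B^c_a$ (if $a>0$), and the pairs $(h_z,V_z)$ for $z\in B^c_{a+1}$ (if $a<l_c$).
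\end{itemize}
Adjoining one of these pairs is a pushout of $M^j_0\to IG^j$. So, for the pasting scheme $\widetilde B=C(\widetilde B^1,\dots,\widetilde B^r)$, the map $F\widetilde B\to K_O$ is $(k+1)$-anodyne. In both cases the full subcategory of $TB^c\times\two$ on the objects in $O$ is $T\widetilde B^c$. Hence $S_O=\Tb\widetilde B$, and $q_O$ extends the canonical map $F\widetilde B\to\Tb\widetilde B$. It is a trivial fibration by $(H'_{k+1})$.

Now suppose that $(a_c,b_c)=(a,b)$ with $a<b$ for some $c$. Define smaller admissible sets $O_1$, $O_2$ and $O_0=O_1\cap O_2$ by replacing this pair with $(a,b-1)$, $(b,b)$ and $(b,b-1)$ respectively. Thus
\[
O\setminus O_1=\{(x^c_b,0)\},\qquad O\setminus O_2=\{(x^c_i,1)\mid a\leq i<b\}.
\]
In $Z^c$ there is no $1$-cell, in either direction, between the element of the first set and an element of the second. So Lemma~\ref{lem:chain} shows that every pasting diagram in $S_O$ lies in $S_{O_1}$ or $S_{O_2}$. Likewise no support meets both sets, so $K_O$ is the pushout of $K_{O_1}\leftarrow K_{O_0}\to K_{O_2}$. Finally, $LG_{O_0}=LG_{O_i}\times_{TG_{O_i}}TG_{O_0}$ for $i=1,2$, because $\arity$ is cartesian. Together with the induction hypothesis, this verifies the assumptions of Lemma~\ref{lem:descent} with $m=k+1$, and so $q_O$ is a trivial fibration.
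\end{proof}

Let $PY\subseteq AY$ be the globular subset consisting of all cells of dimension $<k$, those $k$-cells which are invertible as $(k+1)$-cells of $Y$, and all higher cells between these.

\begin{proposition}\label{prop:arrow-structure}
The functors $A$ and $P$ lift to endofunctors of $\W_N$, in such a way that $p_0$ and $p_1$ are maps in $\W_N$.
\end{proposition}
\begin{proof}
Using Lemma~\ref{lem:free}, we construct $j$-structures on all $AY$ by induction on $j\leq N$, such that
\begin{itemize}
\item[(i)] they are preserved by $p_0$, by $p_1$, and by $Ae$ for every map $e$ in $\W_N$, and
\item[(ii)] they agree with the strict structure when $Y$ is loop-free.
\end{itemize}
There is nothing to do for $j=0$, and for $j<k$ we use the structure of $Y$. In the remaining cases, let $\psi\colon\phi\to\phi'$ be a $j$-dimensional generator of arity $B$.

Suppose $j=k$. Let $B^+$ be the pasting scheme obtained from $B$ by replacing each $k$-globe with a $(k+1)$-globe; its $k$-dimensional boundary is $B$. A diagram $d\colon B\to AY$ is the same as a diagram $d^+\colon B^+\to Y$, and we put
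\begin{equation}\label{eqn:psi-plus}
\psi(d)=\kappa\bigl(\langle\psi,\psi\rangle,B^+\bigr)(d^+)\colon\ \psi(p_0d)\to\psi(p_1d).
\end{equation}
This satisfies (i). When $Y$ is strict it is the strict composite of $d^+$, which gives (ii).

Suppose $j>k$. We first treat the universal diagram $d\colon B\to AK$. Let $c$ be the composite of $Aq\circ d$ in the strict $\omega$-category $AS$, regarded as a $j$-cell. By the induction hypothesis, $Aq$ sends the parallel cells $\phi(sd)$ and $\phi'(td)$ to the source and target of $c$. We construct a cell
\[
(f,g,h,U,V)\colon\phi(sd)\to\phi'(td)
\]
over $c$. Put $f=\psi(p_0d)$ and $g=\psi(p_1d)$. These have the required boundaries by (i), and they lie over $p_0c$ and $p_1c$. Since $q$ is a trivial fibration, we can lift the third component of $c$ to a cell $h$ with the required boundary. Proposition~\ref{prop:paths}(4) then lifts the last two components to cells $U$ and $V$ with the required boundaries and ends. We take this cell as $\psi(d)$.

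Any diagram $B\to AY$ is $Ae\circ d$ for a unique $e\colon K\to Y$, and we put $\psi(Ae\circ d)=Ae(\psi(d))$. This has the correct boundary since $Ae$ preserves the $(j-1)$-structure, and (i) holds by construction. When $Y$ is loop-free, a $j$-cell of $AY$ is determined by its boundary and its images under $p_0$ and $p_1$, so (ii) follows from (i). As $AY$ is $N$-coskeletal, this completes the construction for $A$.

The generators restrict to $PY$. In dimension $k$ this follows from Theorem~\ref{thm:known}(1) applied to \eqref{eqn:psi-plus}. Above dimension $k$, membership in $PY$ depends only on the boundary. By Lemma~\ref{lem:free}, $PY$ is therefore a subobject of $AY$ in $\W_N$. It is functorial because maps preserve invertible cells.
\end{proof}

\begin{proposition}\label{prop:step}
The maps $p_0,p_1\colon PY\to Y$ are trivial fibrations, and $(p_0,p_1)\colon PY\to Y\times Y$ is a $k$-fibration. Consequently $(H_k)$ holds.
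\end{proposition}
\begin{proof}
Consider a lifting problem for $p_0$ against $\iota_j$. For $j<k$ there is nothing to prove, and for $j=k$ we lift a cell $a$ to $\id(a)$. Let $j>k$. We are given $u$, $u'$ and $f$, and the boundaries of the remaining components.

Since $\pi_0$ is a trivial fibration, there is $U$ with the given boundary and $\pi_0U=f\ast u'$. Put $h=\pi_1U$. Since $\pi_1$ is a trivial fibration, there is $V'$ with the boundary required of $V$ and $\pi_1V'=h$. As $u$ is invertible, division gives a cell $g$ with the given boundary and an invertible cell $\alpha\colon\pi_0V'\to u\ast g$. Apply Proposition~\ref{prop:paths}(5) to $V'$, $\alpha$ and $\id(h)$, and let $V$ be the target of the resulting cell. Then $(f,g,h,U,V)$ is a solution. The argument for $p_1$ is symmetric, using division by $u'$.

Next let $c$ be a $j$-cell of $PY$ with $j\geq k$, and let $\alpha$ and $\beta$ be invertible cells with sources $p_0c$ and $p_1c$. It is enough to find a $(j+1)$-cell of $PY$ with source $c$ over $(\alpha,\beta)$, because the trivial fibration $p_0$ reflects invertibility.
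\begin{itemize}
\item If $j=k$ and $c=u$, let $u'$ represent $[\alpha]^{-1}[u][\beta]$ in $h_{k+1}Y$; it is invertible. Put $h=\alpha\ast u'$. Apply Proposition~\ref{prop:paths}(5) to $\delta(u\ast\beta)$, the identity on $u\ast\beta$, and an invertible cell $u\ast\beta\to h$, and let $V$ be the target of the result. Then $(\alpha,\beta,h,\delta h,V)\colon u\to u'$ is as required.
\item If $j>k$ and $c=(f,g,h,U,V)$, then $\alpha\ast u'$ and $u\ast\beta$ are invertible by Theorem~\ref{thm:known}(1). Proposition~\ref{prop:paths}(5) gives $\widetilde U$ with source $U$ and ends $(\alpha\ast u',\id(h))$, and $\widetilde V$ with source $V$ and ends $(u\ast\beta,\id(h))$. Then $(\alpha,\beta,\id(h),\widetilde U,\widetilde V)$ is as required.
\end{itemize}
If $X$ is cofibrant, then $p_0\colon PX\to X$ has a section. So $(H_k)$ follows from Lemma~\ref{lem:path-argument}.
\end{proof}

\subsection{The main theorem}
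\label{subsec:main}
We can now run the induction and let $N$ tend to infinity.

\begin{proposition}\label{prop:limit}
The statement $(H'_0)$ holds in $\W$. That is, for every pasting scheme $B$ and every anodyne map $FB\to Z$ in $\W$, the induced map $Z\to TB$ is a trivial fibration.
\end{proposition}
\begin{proof}
Let $N\geq1$ be finite. In an object of $\W_N$, all cells of dimension $>N$ are invertible, by coinduction. So parallel cells of dimension $\geq N$ are related by $\sim$. An $N$-anodyne map $i$ in $\W_N$ is bijective in dimensions $<N$ and has a retraction $e$. For a cell $y\colon ia\to ib$ of dimension $\geq N$, we have $ey\colon a\to b$ and $iey\sim y$. This proves $(H_N)$. By Proposition~\ref{prop:step} and descending induction, $(H_0)$ holds in $\W_N$, and hence so does $(H'_0)$.

Now let $FB\to Z$ be anodyne in $\W$. Its reflection is anodyne in $\W_N$ by adjointness, so $\cosk_NZ\to\tau_NTB$ is a trivial fibration. This map agrees with $Z\to TB$ in dimensions $<N$. Since $N$ is arbitrary, $Z\to TB$ has lifts against every $\iota_j$.
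\end{proof}

For the rest of the paper we work in $\W$.

\begin{theorem}\label{thm:main}
Every anodyne map of weak $\omega$-categories is a weak equivalence. In particular, this applies to any transfinite composite of
\begin{itemize}
\item pushouts of the maps $\gamma_n\colon FG^{n-1}\to\E^n$, and
\item pushouts of the maps $FG^n\to\E^n$ along invertible $n$-cells.
\end{itemize}
\end{theorem}

To apply Lemma~\ref{lem:path-argument} to an arbitrary domain, we need a path object whose operations preserve degenerate paths on the nose. We cannot simply treat degenerate inputs as a separate case, since a path may become degenerate after applying a map. We therefore record degeneracy as extra data.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The maps listed are anodyne by Lemma~\ref{lem:lift-structure}, so it suffices to prove the first sentence. By Proposition~\ref{prop:limit}, we may take $I$ and $\Pi$ as in Proposition~\ref{prop:paths} with $N=\omega$ and $m=0$.

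For $Y\in\W$, define a globular set $P'Y$ as follows. A $j$-cell is a pair $(U,D)$, where $U\colon G^j\to\Pi Y$ is a globular map and $D\subseteq G^j$ is a globular subset with $U(D)\subseteq\delta(Y)$. Sources and targets are given by restriction. We have natural globular maps
\[
p_\epsilon\colon P'Y\to Y,\quad(U,D)\mapsto\pi_\epsilon U,\qquad\qquad\Delta\colon Y\to P'Y,\quad y\mapsto(\delta y,G^j),
\]
with $p_\epsilon\Delta=1$. A pasting diagram $B\to P'Y$ consists of a globular subset $D\subseteq B$, its \emph{marking}, and a map to $Y$ from the pushout
\[
I(B,D)=IB\amalg_{ID}FD
\]
formed along $\rho$. The map $FB\to I(B,D)$ induced by $i_0$ is a pushout of $ID\amalg_{FD}FB\to IB$, so it is anodyne. By Proposition~\ref{prop:limit}, the induced map $q\colon I(B,D)\to TB$ is a trivial fibration.

We use Lemma~\ref{lem:free} to construct $j$-structures on all $P'Y$ which are preserved by $p_0$, $p_1$, $\Delta$, and $P'e$ for every map $e$. Let $\psi\colon\phi\to\phi'$ be a $j$-dimensional generator of arity $B$, and let $D\subseteq B$. If $D=B$, the diagrams with marking $D$ are those of the form $\Delta d'$, and we put $\psi(\Delta d')=\Delta\psi(d')$.

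If $D\neq B$, let $Z=I(B,D)$ and let $d\colon B\to P'Z$ be the universal diagram with marking $D$. Let $c\in(TB)_j$ be the composite of $B$. Since $\pi_0=\pi_1$ on $\Pi TB$, both $qp_0d$ and $qp_1d$ are the unit $B\to TB$. So $\psi(p_0d)$ and $\psi(p_1d)$ both lie over $c$. By the induction hypothesis, the cells of $\Pi Z$ underlying $\phi(sd)$ and $\phi'(td)$ lie over the source and target of $\delta c$. Proposition~\ref{prop:paths}(4) therefore gives a $j$-cell $U$ of $\Pi Z$ between them, with ends $\psi(p_0d)$ and $\psi(p_1d)$. The markings of $\phi(sd)$ and $\phi'(td)$ determine a subset $D'\subseteq\partial G^j$, and we put $\psi(d)=(U,D')$. Any diagram with marking $D$ is $P'e\circ d$ for a unique $e\colon Z\to Y$, and we put $\psi(P'e\circ d)=P'e(\psi(d))$.

In both cases the induction hypothesis shows that the chosen cell has the correct boundary. The preservation properties hold by construction, because $P'e$ does not change markings. Thus $P'$ becomes an endofunctor of $\W$, and $p_0,p_1,\Delta$ are maps in $\W$.

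A cell of $\Pi Y$ whose boundary has been lifted to $P'Y$ can itself be lifted, by using the marking of the boundary. So $P'Y\to\Pi Y$ is a trivial fibration, and hence so are $p_0$ and $p_1$. Given a $j$-cell $(U,D)$ and invertible cells $\alpha_0,\alpha_1$ out of its ends, take the $(j+1)$-cell provided by Proposition~\ref{prop:paths}(5), and mark it by the image of $D$ under the source inclusion $G^j\to G^{j+1}$. The result has source $(U,D)$ and lies over $(\alpha_0,\alpha_1)$. It is invertible because $p_0$ reflects invertibility. Hence $(p_0,p_1)$ is a fibration. Lemma~\ref{lem:path-argument}, applied with the section $\Delta$, finishes the proof.
\end{proof}

\begin{corollary}[Coherence for pastings of invertible cells]\label{cor:pasting}
Let $B$ be a pasting scheme of dimension $n\geq1$, and let $\E(B)$ be obtained from $FB$ by freely adjoining an invertibility structure on each $n$-cell of $B$. Then there is a trivial fibration $\E(B)\to T(\partial B)$. In particular,
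\begin{enumerate}
\item every cell of $\E(B)$ of dimension $\geq n$ is invertible, and
\item $a\sim b$ holds for all parallel cells $a,b$ of $\E(B)$ of dimension $\geq n$.
\end{enumerate}
\end{corollary}
\begin{proof}
The $n$-cells of $B$ form strings $x_0\to x_1\to\dots\to x_l$, and $B$ is obtained from its source $\partial B$ by attaching each string at its first vertex $x_0$. So $F(\partial B)\to\E(B)$ is a composite of pushouts of $\gamma_n$, and Proposition~\ref{prop:limit} gives the trivial fibration. In dimensions $\geq n$, all cells of $T(\partial B)$ are identities, and parallel cells are equal. This gives (1) and (2).
\end{proof}

Any pasting diagram $B\to X$ with invertible $n$-cells extends to a map $\E(B)\to X$. So (1) contains Theorem~\ref{thm:known}(1), and (2) is the coherence statement promised in the introduction. For $B=G^1$, the corollary says that the walking equivalence $\E^1$ is contractible.

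\begin{corollary}\label{cor:model}
The category $\W$ of weak $\omega$-categories and strict $\omega$-functors has a combinatorial Quillen model structure whose weak equivalences are the $\omega$-weak equivalences and whose fibrations are the $\omega$-equifibrations. The maps $F\iota_n$ generate the cofibrations, the maps $\gamma_n$ generate the trivial cofibrations, and every object is fibrant.
\end{corollary}
\begin{proof}
We have two cofibrantly generated weak factorisation systems, and the weak equivalences satisfy 2-out-of-3 and are closed under retracts. By Lemma~\ref{lem:basic}(2), the trivial fibrations are exactly the fibrations which are weak equivalences. By Theorem~\ref{thm:main}, an anodyne map is both a cofibration and a weak equivalence. Conversely, factor a map with these two properties as an anodyne map followed by a fibration. The fibration is then trivial, so the given map is a retract of the anodyne one.
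\end{proof}

\begin{corollary}\label{cor:unique}
For each $n\geq1$, the codiagonal $\E^n\amalg_{FG^n}\E^n\to\E^n$ is a weak equivalence.
\end{corollary}
\begin{proof}
It is a retraction of either coprojection, and these are weak equivalences by Theorem~\ref{thm:main}.
\end{proof}

Since $FG^n\to\E^n$ is a cofibration between cofibrant objects, this says that it is a homotopy epimorphism. In other words, the space of invertibility structures on a given cell is empty or contractible.

\subsection{The core as a Grothendieck \texorpdfstring{$\infty$}{infinity}-groupoid}
A \emph{weak $\omega$-groupoid} is a weak $\omega$-category all of whose positive-dimensional cells are invertible. By \cite[Section~3.4]{FHM1}, each $Y\in\W$ has a largest weak $\omega$-subgroupoid $\core(Y)$, through which every map from a weak $\omega$-groupoid factors. It contains all $0$-cells, and contains a higher cell exactly when that cell is invertible and its source and target lie in $\core(Y)$. In a weak $\omega$-groupoid, inverses merely exist, whereas Grothendieck's definition asks for inversion operations with all their coherences. We finish by showing that the latter come for free.

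Let $\Gpd$ be the category of weak $\omega$-categories equipped with a choice of cells
\[
v,w\colon y\to x,\qquad p\colon u\ast_{n-1}v\to\id(x),\qquad q\colon w\ast_{n-1}u\to\id(y)
\]
for every $n\geq1$ and every $n$-cell $u\colon x\to y$. Its morphisms are the maps preserving these choices. Structures of this kind were used by Lanari \cite{Lanari} in his treatment of $3$-groupoids. Iterating the choices gives each positive-dimensional cell an invertibility structure. So the objects in the image of the forgetful functor $|{-}|\colon\Gpd\to\W$ are exactly the weak $\omega$-groupoids. This functor is a finitary, limit-preserving functor between locally presentable categories, so it has a left adjoint $\Lambda$.

\begin{lemma}[{Cf.\ \cite{Nikolaus}}]\label{lem:unit}
If $X$ is a weak $\omega$-groupoid, then the unit $X\to|\Lambda X|$ is a weak equivalence.
\end{lemma}
\begin{proof}
Factor the unit as an anodyne map $i\colon X\to Y$ followed by a fibration $f$. Let $u$ be an $n$-cell of $\core(Y)$ with $n\geq1$. By Lemma~\ref{lem:lift-structure}, the cells chosen for $fu$ lift to cells $v,w,p,q$ for $u$, with $p$ and $q$ invertible. The classes $[v]$ and $[w]$ are one-sided inverses of the isomorphism $[u]$ in $h_nY$, so $v$ and $w$ are invertible too. Hence all four cells lie in $\core(Y)$.

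This makes $\core(Y)$ an object of $\Gpd$ on which $f$ restricts to a morphism of $\Gpd$. Since $i$ lands in $\core(Y)$, it induces a morphism $\Lambda X\to\core(Y)$, which is a section of $f$ under $X$. So the unit is a retract of $i$, and Theorem~\ref{thm:main} applies.
\end{proof}

Recall from \cite[Section~2]{Ara} that a \emph{coherator} is a globular theory with the following two properties.
\begin{itemize}
\item It is built from the initial globular theory in a sequence of stages. Each stage freely adjoins operations with prescribed parallel sources and targets, where an operation of dimension $j$ has as arity a pasting scheme of dimension $j$.
\item For each pasting scheme $B$ of dimension $j$, every parallel pair of $(j-1)$-cells in the free model on $B$ bounds a $j$-cell.
\end{itemize}
The models of a coherator are called \emph{Grothendieck $\infty$-groupoids}.

\begin{theorem}\label{thm:core}
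The category $\Gpd$ is the category of Grothendieck $\infty$-groupoids for a coherator. Thus the core of any weak $\omega$-category underlies a Grothendieck $\infty$-groupoid, with the same cells and the same pasting operations. Moreover, $|{-}|$ induces an equivalence between the localisations of $\Gpd$ and of the category of weak $\omega$-groupoids at their weak equivalences.
\end{theorem}
\begin{proof}
Consider the globular theory whose $j$-th stage adjoins the $j$-dimensional generators of $L$, the operations $v,w$ of arity $G^j$ and, if $j\geq2$, the operations $p,q$ of arity $G^{j-1}$. By Lemma~\ref{lem:free}, the sources and targets of these operations are defined at the preceding stage, and the category of models is $\Gpd$. The free model on a pasting scheme $B$ is $\Lambda FB$. We show that $|\Lambda FB|\to1$ is a trivial fibration.

The globular set $B$ is obtained from $G^0$ by finitely many pushouts of source inclusions $G^{j-1}\to G^j$. Let $Z$ be obtained from $FB$ by freely adjoining an invertibility structure on the top cell of each of these globes. Then $FG^0\to Z$ is a composite of pushouts of maps $\gamma_j$, so $Z\to TG^0=1$ is a trivial fibration by Proposition~\ref{prop:limit}. In particular $Z$ is a weak $\omega$-groupoid. By Lemmas~\ref{lem:unit} and~\ref{lem:basic}(3), $|\Lambda Z|\to1$ is a trivial fibration as well. The unit $FB\to|\Lambda FB|$ extends to $Z$, since its codomain is a weak $\omega$-groupoid. Hence $\Lambda FB$ is a retract of $\Lambda Z$, which proves the claim. So the theory is a coherator.

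By \cite[Theorem~4.18]{Ara}, a morphism $f$ of Grothendieck $\infty$-groupoids is a weak equivalence exactly when every lifting problem against a map $\iota_j$ has a solution up to a $(j+1)$-cell. This says that $|f|$ is a weak equivalence in our sense. The adjunction $\Lambda\dashv|{-}|$ restricts to weak $\omega$-groupoids, where its unit is a weak equivalence by Lemma~\ref{lem:unit}. By 2-out-of-3, the restricted $\Lambda$ preserves weak equivalences and the counit is a weak equivalence. So the adjunction induces an equivalence of localisations.
\end{proof}

For every coherator, the homotopy category of Grothendieck $\infty$-groupoids is equivalent to that of spaces, by \cite{OpenAI} together with \cite[Corollary~5.3.13]{Henry}. Combining this with Theorem~\ref{thm:core} gives the following form, for Leinster's operad, of the hypothesis proposed by Batanin \cite{Batanin}. It is the only statement in this paper whose proof relies on a result of \cite{OpenAI}.

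\begin{corollary}
The localisation of the category of weak $\omega$-groupoids and strict $\omega$-functors at the $\omega$-weak equivalences is equivalent to the homotopy category of spaces.\qed
\end{corollary}

\begin{thebibliography}{99}
\bibitem{Ara} D.~Ara, \emph{On the homotopy theory of Grothendieck $\infty$-groupoids}, J. Pure Appl. Algebra 217 (2013); arXiv:1206.2941.
\bibitem{Batanin} M.~A.~Batanin, \emph{Monoidal globular categories as a natural environment for the theory of weak $n$-categories}, Adv. Math. 136 (1998).
\bibitem{BCM} T.~Benjamin, C.~Champin and I.~Markakis, \emph{A type theory for invertibility in weak $\omega$-categories}, arXiv:2602.16602.
\bibitem{BM} T.~Benjamin and I.~Markakis, \emph{Invertible cells in $\omega$-categories}, arXiv:2406.12127.
\bibitem{Bourke} J.~Bourke, \emph{Iterated algebraic injectivity and the faithfulness conjecture}, Higher Structures 4 (2020).
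\bibitem{Cheng} E.~Cheng, \emph{Monad interleaving: a construction of the operad for Leinster's weak $\omega$-categories}, arXiv:math/0309336.
\bibitem{FHM1} S.~Fujii, K.~Hoshino and Y.~Maehara, \emph{Weakly invertible cells in a weak $\omega$-category}, arXiv:2303.14907.
\bibitem{FHM2} S.~Fujii, K.~Hoshino and Y.~Maehara, \emph{$\omega$-weak equivalences between weak $\omega$-categories}, arXiv:2406.13240.
\bibitem{FHM3} S.~Fujii, K.~Hoshino and Y.~Maehara, \emph{$\omega$-equifibrations between strict and weak $\omega$-categories}, arXiv:2511.09849.
\bibitem{HLOR} A.~Hadzihasanovic, F.~Loubaton, V.~Ozornova and M.~Rovelli, \emph{A model for the coherent walking $\omega$-equivalence}, preprint, 2024.
\bibitem{Henry} S.~Henry, \emph{Algebraic models of homotopy types and the homotopy hypothesis}, arXiv:1609.04622.
\bibitem{HL} S.~Henry and E.~Lanari, \emph{On the homotopy hypothesis in dimension 3}, arXiv:1905.05625.
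\bibitem{LMW} Y.~Lafont, F.~M\'etayer and K.~Worytkiewicz, \emph{A folk model structure on omega-cat}, Adv. Math. 224 (2010).
\bibitem{Lanari} E.~Lanari, \emph{A semi-model structure for Grothendieck weak 3-groupoids}, arXiv:1809.07923.
\bibitem{Leinster} T.~Leinster, \emph{Higher operads, higher categories}, London Math. Soc. Lecture Note Ser. 298, Cambridge University Press, 2004.
\bibitem{Nikolaus} T.~Nikolaus, \emph{Algebraic models for higher categories}, Indag. Math. 21 (2011).
\bibitem{OpenAI} OpenAI, \emph{The Grothendieck homotopy hypothesis via elementary expansions}, preprint, 24 September 2026, \texttt{github.com/openai/math}.
\bibitem{Rice} A.~Rice, \emph{Coinductive invertibility in higher categories}, preprint, 2020.
\end{thebibliography}
\end{document}
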